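# Suslin's conjecture, the order of the generic element of SK₁, and the unramified cohomology of SL₁(A)

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $A$ be a central simple algebra of degree $N$ and exponent $e$ over a field $F$, and let $G=\mathrm{SL}_1(A)$. The generic point of $G$ defines the *generic element* $\xi\in SK_1(A_{F(G)})$. Wang proved that $SK_1(A)=0$ if $\operatorname{ind}A$ is square-free. In 1991 Suslin conjectured the converse: if $\operatorname{ind}A$ is not square-free, then $\xi\ne0$ ([Su], [ABGV, Conj. 11.4]).

**Previous results.**

- Merkurjev proved the conjecture when $4\mid\operatorname{ind}A$ [M1, M2]. His 2014 preprint [M3] announces $\xi\neq0$ in general. I know of no published version, and the later account [Bh] records only the case $4\mid\operatorname{ind}A$. No result of [M3] is used here.
- Kahn [Ka] proved that the invariants of $SK_1(A)$ with values in $H^4(-,\mathbb Q/\mathbb Z(3))$ form a finite cyclic group, of order at most $\operatorname{ind}(A)/p$ when $A$ is $p$-primary and nonsplit. Building on work of Rost and Merkurjev, he showed that its order is 2 if $e=2<\operatorname{ind}A$. Wouters [Wo] showed that it is nonzero for Platonov's examples.

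**Results of this paper.** Put
$$q=q(A)=\gcd_{j\ge1}\ j^2\operatorname{ind}(A^{\otimes j}).$$
Then $e\mid q$, $q\mid e^2$ and $q\mid\operatorname{ind}A$.

**Theorem A.** *Over any field $F$, if $d^2$ divides $q(A)$, then $d$ divides the order of $\xi$.*

**Corollary.** *If $\operatorname{ind}A$ is not square-free, then $\xi\ne0$, and $G$ is neither stably nor retract rational.*

**Theorem B.** *For every prime $p\ne\operatorname{char}F$, the group*
$$H^4_{\rm nr}(F(G)/F,\mathbb Q_p/\mathbb Z_p(3))\,\big/\,H^4(F,\mathbb Q_p/\mathbb Z_p(3))$$
*is cyclic, and its order is the $p$-part of $q/e$.*

The Corollary is Suslin's conjecture. Both theorems go beyond the statement announced in [M3]. Theorem A produces elements of higher prime-power order, which is new even for $p=2$. For example, if $A$ has index $p^r$ over a local or global field, the order of $\xi$ is divisible by $p^{\lfloor r/2\rfloor}$. Theorem B determines the order of Kahn's invariant for every algebra, away from the characteristic.

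Theorem A is only a lower bound for the order of $\xi$. Its $p$-part for $p=\operatorname{char}F$ uses the recent preprint [BH]. Everything else rests on published results.

**Method.** Kahn and Levine [KL] prove that $SK_1$ and $SK_2$ vanish in square-free index. They combine the slice filtration, Quillen's computation of the $K$-theory of Severi–Brauer varieties, and the Beilinson–Lichtenbaum comparison. Our proof of non-vanishing has similar ingredients, though its slices are those of algebraic cobordism rather than those of $K$-theory.

Section 2 reduces the problem to deciding which multiples of an étale class are motivic. This is essentially Kahn's construction [Ka]. The idea of testing such classes against the $K$-theory of the Severi–Brauer variety I recall from Merkurjev's work. The new argument is in §§3–4. It rests on the fact that the dual of a one-dimensional $p$-divisible group of height at most 2 has dimension at most 1.

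## 1. Conventions and cited results

Fix a prime $p$. All cohomology groups, Chow groups and Brauer groups are localized at $p$. Outside §5, divisibility is meant in $\mathbb Z_{(p)}$. We write $H^{a,b}$ and $H^{a,b}_{\rm et}$ for motivic and étale motivic cohomology. A bar denotes extension to a separable closure $F_s$. Groups are pointed by 1, and a tilde denotes reduced cohomology.

**(T1) Beilinson–Lichtenbaum** ([Vo], [GL]). For $V$ smooth and connected, $H^{a,b}(V)=H^{a,b}_{\rm et}(V)$ if $a\le b+1$. There is a natural exact sequence
$$0\to H^{5,3}(V)\to H^{5,3}_{\rm et}(V)\to H^0(V,\mathcal H)\to CH^3(V),$$
where $\mathcal H$ is the Zariski sheaf $\mathcal H^4(\mathbb Q_p/\mathbb Z_p(3))$. By Bloch–Ogus and Gros–Suwa, $H^0(V,\mathcal H)$ injects into the generic stalk. For a field $K$, we have $H^{5,3}(K)=0$ and $H^{5,3}_{\rm et}(K)=H^4(K,\mathbb Q_p/\mathbb Z_p(3))$.

**(T2) Split groups** [Pu]. The Chern classes $c_j:K_1(V)\to H^{2j-1,j}(V)$ are additive. We normalize their signs so that $c_j(t\cdot[L])=\{t\}c_1(L)^{j-1}$ for a unit $t$ and a line bundle $L$. Write $c_j$ also for the class of the tautological element of $K_1(\mathrm{GL}_N)$. For smooth $S$, the $H^{*,*}(S)$-module $H^{*,*}(\mathrm{GL}_N\times S)$ is free on the square-free monomials in $c_1,\dots,c_N$. The same holds for $\mathrm{SL}_N$ with $c_2,\dots,c_N$.

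**(T3) Cobordism.** Let $E=MGL_{(p)}$. Let $\mathbb L=\bigoplus\mathbb L_i$ be the $p$-localized Lazard ring, and $I=\mathbb L_{>0}$. The slices of $E$ are $s_iE=\Sigma^{2i,i}H\mathbb L_i$, compatibly with the action of $\mathbb L$. The effective cover $f_iE$ is $i$-connective, and $E^{2*,*}(F)=\mathbb L$. These facts follow from the Hopkins–Morel isomorphism ([Sp], [Ho, §8]), proved in [Ho] for $p\ne\operatorname{char}F$ and in [BH] for $p=\operatorname{char}F$.

We also use the usual formalism of oriented theories [De]: projective push-forwards, the projective bundle theorem, and Mishchenko's formula $\omega(h)=\sum[\mathbb P^i]h^i$ for the invariant differential $\omega(h)\,dh$.

**(T4) Quillen** [Q, §8]. Let $X$ be the Severi–Brauer variety of $A$, and $L$ the tautological line bundle on $\bar X=\mathbb P^{N-1}$. Put $\iota_j=\operatorname{ind}(A^{\otimes j})$. The image of $K_0(X)$ in $K_0(\bar X)$ is spanned by the classes $\iota_j[L^j]$, $0\le j<N$.

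**Reflections.** Let $J$ be the variety of idempotents of reduced rank one in $A$. The map $J\to X$ is a torsor under a vector bundle, so it is an $\mathbb A^1$-equivalence. Define
$$r:\mathbb G_m\times J\to \mathrm{GL}_1(A),\qquad r(t,\epsilon)=1+(t-1)\epsilon,$$
$$\gamma:\mathbb G_m\times J^2\to G,\qquad \gamma(t,\epsilon_0,\epsilon_1)=r(t,\epsilon_0)^{-1}r(t,\epsilon_1).$$
Over $F_s$, the map $r$ pulls the tautological $K_1$-class back to $t\cdot[L]$. With $h=c_1(L)$, this gives
$$r^*c_j=\{t\}h^{j-1},\qquad \gamma^*c_j=\{t\}(h_1^{j-1}-h_0^{j-1}).\tag{1}$$
Inner automorphisms preserve the tautological class, so the $c_j$ are Galois invariant.

## 2. The invariant

**Lemma 2.1.** *If $N\ge2$, then $H^{3,2}(G)\cong H^{3,2}(\bar G)=\mathbb Z_{(p)}c_2$. For $V=G$ or $G\times G$, the map $\tilde H^{5,3}_{\rm et}(V)\to\tilde H^{5,3}_{\rm et}(\bar V)$ is injective. If $N\ge3$, then $\lambda c_3$ comes from $\tilde H^{5,3}_{\rm et}(G)$ if and only if $e\mid2\lambda$.*

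*Proof.* Use (T1), (T2) and the Hochschild–Serre spectral sequence. In weight 2, the reduced cohomology of $\bar G$ begins in degree 3. This gives the first claim.

In weight 3 it begins with $\tilde H^{4,3}(\bar G)=F_s^\times\cdot c_2$. By Hilbert 90 we get an exact sequence
$$0\to\tilde H^{5,3}_{\rm et}(G)\to\tilde H^{5,3}_{\rm et}(\bar G)^{\rm Gal}\xrightarrow{d_2}\operatorname{Br}(F)\cdot c_2 .$$
Injectivity for $G\times G$ follows in the same way.

To find $d_2c_3$, work on $\mathrm{GL}_1(A)$. There $d_2c_3=\eta c_2+\chi c_1c_2$, with $\eta\in\operatorname{Br}F$ and $\chi\in H^2(F,\mathbb Z_{(p)})$. The character $\chi$ dies over the splitting field $F(X)$, in which $F$ is algebraically closed. Hence $\chi=0$. Now pull back by $r$. Since $d_2h=\pm[A]$, formula (1) and the Leibniz rule give
$$\eta\{t\}h=d_2(\{t\}h^2)=\pm2[A]\{t\}h .$$
The Galois module $F_s^\times\cdot\{t\}h$ is a direct summand of $H^{4,3}(\mathbb G_m\times\bar J)$, so $\eta=\pm2[A]$. ∎

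Through the end of §4, assume $p\mid e$ and $N\ge3$. Let $y\in\tilde H^{5,3}_{\rm et}(G)$ be the unique class with $\bar y=(e/2)c_3$. Let $o(A)$ be its order modulo $\tilde H^{5,3}(G)$.

**Lemma 2.2.** *For each field $K/F$, the map $g\mapsto g^*y$ induces a homomorphism*
$$y_K:SK_1(A_K)\to H^4(K,\mathbb Q_p/\mathbb Z_p(3)).$$
*The element $y_{F(G)}(\xi)$ has order $o(A)$, and $o(M_k(A))=o(A)$ for all $k$.*

*Proof.* The class $c_3$ is additive. By injectivity for $G\times G$, so is $y$. Thus $g\mapsto g^*y$ is a homomorphism on $G(K)$.

By uniqueness, $y$ is the restriction of the corresponding class on $\mathrm{SL}_1(M_k(A))$. For $k\ge3$, the kernel of $\mathrm{SL}_k(A_K)\to SK_1(A_K)$ is the elementary subgroup, which is perfect. So $y_K$ exists and is the same for $A$ and $M_k(A)$.

By (T1), three conditions on an integer $m$ are equivalent: $my$ is motivic; $my_K=0$ for all $K$; and $my_{F(G)}(\xi)=0$. The remaining claims follow. ∎

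## 3. Formal groups of height at most two

Let $n$ be the $p$-part of $q$. Put
$$N_0=\operatorname{ind}A,\qquad R=\mathbb L/n,\qquad \nu=[\mathbb P^{N_0-1}]\in I .$$
The Todd genus of $\nu$ is 1. So $\nu$ is nonzero in the polynomial ring $\mathbb L/p$, and it is a non-zero-divisor in $R$.

A *test ring* is a localization $\Lambda$ of $R/\nu^3$ at a minimal prime. The test rings correspond to the irreducible factors of $\nu$ in $\mathbb L/p$. There are finitely many, and each is an Artinian local ring.

**Lemma 3.1.** *(a) Let $k\le3$. An element of $R$ that maps into $\nu^k\Lambda$ for every test ring $\Lambda$ lies in $\nu^kR$.*

*(b) Over the residue field of a test ring, the universal formal group law has height at most 2.*

*Proof.* (a) Filter $R/\nu^k$ by powers of $p$. The nonzero graded pieces are copies of $\mathbb L/(p,\nu^k)$. By unique factorization, this ring injects into the product of its localizations at its minimal primes.

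(b) The coefficients of $h^p$ and $h^{p^2}$ in $[p](h)$ belong to a system of polynomial generators of $\mathbb L/p$. No irreducible polynomial divides both. ∎

Write $\oplus$ for the group law and $\nabla f=f'/\omega$ for the invariant derivation. A *distribution of order $\le k$* over $\Lambda$ is a $\Lambda$-linear form on $\Lambda[[h]]$ that kills $(h^{k+1})$. Distributions form a commutative $\Lambda$-algebra $\mathcal D$ under
$$(\mu\mu')(f)=(\mu\otimes\mu')\big(f(x\oplus x')\big),$$
with augmentation $\mu\mapsto\mu(1)$. Let $D(f)=f'(0)$. Then $(\mu D)(f)=\mu(\nabla f)$. In particular $D^2(f)=(\nabla^2f)(0)$, which is already defined over $\mathbb L$.

**Lemma 3.2.** *Over each test ring there are distributions $u,\Psi,\alpha$ such that*
$$u(1)=0,\qquad \Psi u=D^2,\qquad \nu\Psi=-\alpha D^2 .$$

*Proof.* Let $\mu(f)$ be the coefficient of $h^{N_0-1}$ in $f\omega$. Then $\mu(1)=\nu$. Also, $(\mu D)(f)$ is the coefficient of $h^{N_0-1}$ in $f'$, which is divisible by $N_0$. Since $n\mid N_0$, we have $\mu D=0$.

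The ring $\Lambda$ is Artinian and the height is finite. Hence the ideals $([p^m](h))$ are cofinal with the powers of $(h)$. It follows that $\mathcal D=\bigcup_m\mathcal D_m$, where $\mathcal D_m$ is the coordinate ring of the Cartier dual of the finite flat group scheme $\ker[p^m]$.

The augmentation ideal of $\mathcal D_m$ is principal. Since $\mathcal D_m$ is Artinian, this can be checked locally. Away from the origin, the ideal is the unit ideal. At the origin, Nakayama's lemma shows that its minimal number of generators is the dimension of the tangent space of the special fibre. This is the dimension of the dual $p$-divisible group, which equals $\text{height}-1\le1$ [Ta, §2.3].

Choose $m$ with $D,\mu\in\mathcal D_m$, and let $u$ generate the augmentation ideal. Write $D=uD'$ and $\mu-\nu=u\alpha$, and put $\Psi=DD'$. Then $\Psi u=D^2$ and
$$\nu\Psi=(\mu-u\alpha)DD'=-\alpha D^2 .\qquad∎$$

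Fix such distributions over every test ring. Call $N$ *large* if $N>\operatorname{ord}\Psi+\operatorname{ord}u$ and $N>\operatorname{ord}\alpha+2$ over all of them. This condition depends only on $n$ and $N_0$. We can therefore arrange it by replacing $A$ with $M_k(A)$.

## 4. The main divisibility

**Proposition 4.1.** *Let $N$ be large. If $w\in\tilde H^{5,3}(G)$ and $\bar w=\lambda c_3$, then $n\mid2\lambda$.*

For a pointed motivic space $Z$, put $E^{[j]}(Z)=\bigoplus_b\tilde E^{2b+j,b}(Z)$, and define $H^{[j]}(Z)$ similarly. For a smooth variety $S$, put $\Omega(S)=E^{[0]}(S_+)$. Recall that $H^{[j]}(S_+)=0$ for $j>0$. All spaces below are built from finitely many smooth varieties by taking cofibres.

### Consequences of the slice filtration

**Lemma 4.2.** *Suppose $H^{[j]}(Z)=0$ for all $j>j_0$. Then $E^{[j]}(Z)=0$ for $j>j_0$, and*
$$E^{[j_0]}(Z)/I\,E^{[j_0]}(Z)\cong H^{[j_0]}(Z).$$

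*Proof.* By (T3), $(s_iE)^{[j]}(Z)=\mathbb L_i\otimes H^{[j]}(Z)$. By connectivity, the $f_iE$-cohomology of $Z$ vanishes in any fixed bidegree once $i$ is large. Descending induction on $i$ gives $(f_iE)^{[j]}(Z)=0$ for $j>j_0$. Hence the sequences
$$(f_{i+1}E)^{[j_0]}(Z)\to(f_iE)^{[j_0]}(Z)\to\mathbb L_i\otimes H^{[j_0]}(Z)\to0$$
are exact. The case $i=0$ gives surjectivity. Consequently $\mathbb L_i\otimes E^{[j_0]}(Z)$, which maps to the middle term, surjects onto the last term. By descending induction again, the image of $(f_1E)^{[j_0]}(Z)$ in $E^{[j_0]}(Z)$ is $I\,E^{[j_0]}(Z)$. ∎

Suppose that $A$ splits over every residue field of a smooth variety $S$. The coniveau spectral sequence over $S$, together with (T2) and Lemma 4.2, gives
$$H^{[j]}(G\wedge S_+)=0=E^{[j]}(G\wedge S_+)\qquad(j\ge0).\tag{2}$$
Likewise $E^{[-1]}(\bar G\wedge\bar G\wedge\bar S_+)=0$. So every class in $E^{[-1]}(\bar G\wedge\bar S_+)$ is additive with respect to multiplication in $\bar G$.

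For any smooth $S$, let $Z_S$ be the cofibre of the projection $G\wedge S_+\to G$. Put
$$P(S)=E^{[-1]}(G\wedge S_+),\qquad M(S)=E^{[0]}(Z_S),\qquad Q=E^{[0]}(G).$$
There is an exact sequence of $\mathbb L$-modules, natural in $S$:
$$P(\operatorname{Spec}F)\to P(S)\xrightarrow{\partial}M(S)\to Q.\tag{3}$$
Moreover,
$$\nu Q=0.\tag{4}$$
Indeed, let $X_0$ be the Severi–Brauer variety of the division algebra underlying $A$. By (2), every element of $Q$ pulls back to zero on $G\times X_0$. By the projection formula it is killed by $[X_0]\in\mathbb L$. Extending scalars shows that $[X_0]=\nu$.

### Rational cobordism classes

Now let $h$ denote $c_1(L)$ in cobordism, so that $\Omega(\bar J)=\Omega(\bar X)=\mathbb L[h]/(h^N)$. Call a class *rational* if it is defined over $F$.

**Lemma 4.3.** *If $f(h)\in\Omega(\bar X)$ is rational, then $\nabla^2f\equiv0\pmod{(n,h^{N-2})}$.*

*Proof.* Put $B=\mathbb Z_{(p)}[\beta^{\pm1},b_1,b_2,\dots]$. The map $MGL\to KGL\wedge MGL$ gives natural ring homomorphisms $\Omega(S)\to K_0(S)\otimes B$ [NSØ]. They send $c_1(L)$ to $\vartheta(\beta^{-1}(1-L^{-1}))$, where $\vartheta(x)=x+\sum b_ix^{i+1}$. By the Hattori–Stong theorem [Ha], the coefficient map $\mathbb L\to B$ is a split injection of groups. So $\mathbb L/n\to B/n$ is injective.

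Over $B$ we have $[L]=g(h)$, where $g=(1-\beta\vartheta^{-1}(h))^{-1}$. This series satisfies $g(x\oplus x')=g(x)g(x')$, so $\nabla g^j=j\beta g^j$. By (T4), $f\equiv\sum a_j\iota_jg^j\pmod{h^N}$ with $a_j\in B$. Therefore
$$\nabla^2f\equiv\beta^2\sum a_j\,j^2\iota_j\,g^j\pmod{h^{N-2}},$$
and $n$ divides every $j^2\iota_j$. ∎

The first projection $X\times X\to X$ is a projective bundle whose tautological line bundle becomes $L_1\otimes L_0^{-1}$ over $F_s$. So every rational class on $\bar X\times\bar X$ has the form
$$\theta(h_0,h_1)=\sum_jf_j(h_0)\,(h_1\ominus h_0)^j,\qquad f_j\text{ rational}.\tag{5}$$

### A linear form on $P(J)$

Let $\phi\in P(J^k)$. Pull it back along
$$\gamma\wedge\mathrm{id}:\mathbb G_m\wedge(J^2\times J^k)_+\to G\wedge J^k_+$$
and remove $\mathbb G_m$ by the suspension isomorphism. This gives a class in $\Omega(J^2\times J^k)$. Write its image over $F_s$ as $\Gamma_\phi(h_0,h_1;s)$, where $s$ stands for the classes $c_1(L)$ on the factors of $J^k$.

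We have $\gamma(t,\epsilon_0,\epsilon_1)\gamma(t,\epsilon_1,\epsilon_2)=\gamma(t,\epsilon_0,\epsilon_2)$. The additivity noted after (2) therefore gives
$$\Gamma_\phi(h_0,h_2;s)=\Gamma_\phi(h_0,h_1;s)+\Gamma_\phi(h_1,h_2;s).\tag{6}$$

For $\phi\in P(J)$, define
$$\theta_\phi(h_0,h_1)=\Gamma_\phi(h_0,h_1;h_0),\qquad \ell(\phi)=D^2\big(\theta_\phi(0,h)\big)\in R .$$
The class $\theta_\phi$ is rational, since it is obtained by restricting to a diagonal. The map $\ell$ is $\mathbb L$-linear. Let $p_0,p_1:J^2\to J$ be the projections, and put $\delta=p_1^*-p_0^*$.

**Lemma 4.4.** *Let $N$ be large and $k\in\{1,2\}$. If $\delta\phi\in\nu^kP(J^2)$, then $\ell(\phi)\in\nu^kR$.*

*Proof.* Write $\theta=\theta_\phi$ in the form (5). In $\mathbb L[x,x']/(x,x')^N$, put
$$\sigma=\Gamma_{\delta\phi}(x,x\oplus x';0,x).$$
By hypothesis, $\sigma$ is divisible by $\nu^k$. By (5) and (6),
$$\begin{aligned}\sigma&=\Gamma_\phi(x,x\oplus x';x)-\Gamma_\phi(x,x\oplus x';0)\\&=\sum_jf_j(x)\,x'^j-\theta(0,x\oplus x')+\theta(0,x).\end{aligned}$$
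Pass to a test ring $\Lambda$ and apply $\Psi\otimes u$. This is allowed because $N$ is large. Since $\Psi u=D^2$ and $u(1)=0$, we obtain
$$(\Psi\otimes u)(\sigma)=\sum_j\Psi(f_j)\,u(h^j)-\ell(\phi).$$
By Lemmas 3.2 and 4.3, $\nu\Psi(f_j)=-\alpha(\nabla^2f_j)=0$. Hence $\nu\ell(\phi)\in\nu^{k+1}\Lambda$ for every test ring. Lemma 3.1(a) gives $\nu\ell(\phi)\in\nu^{k+1}R$. Now cancel $\nu$. ∎

**Lemma 4.5.** *Let $N$ be large. For every $m\in M(J)$ there is $\phi\in P(J)$ with $\partial\phi=\nu m$ and $\ell(\phi)\in\nu R$.*

*Proof.* By (3) and (4), there is $\phi$ with $\partial\phi=\nu m$. The element $\delta m$ maps to zero in $Q$, so $\delta m=\partial\psi$ for some $\psi\in P(J^2)$. By (3), the element $\rho=\delta\phi-\nu\psi$ comes from $P(\operatorname{Spec}F)$.

Let $\Delta:J\to J^2$ be the diagonal. Since $\Delta^*\delta=0$, we have
$$\rho=p_0^*\Delta^*\rho=-\nu\,p_0^*\Delta^*\psi .$$
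So $\delta\phi\in\nu P(J^2)$, and Lemma 4.4 applies. ∎

### Proof of Proposition 4.1

By (2) and Lemma 4.2, the pull-back of $w$ to $G\wedge J_+$ lifts to some $\tilde w\in P(J)$.

By (2), $H^{[j]}(Z_J)=0$ for $j>0$. The image of $\partial\tilde w$ in $H^{[0]}(Z_J)$ is zero, because $w$ is defined on $G$. Lemma 4.2 therefore gives
$$\partial\tilde w=\sum_ix_im_i,\qquad x_i\in I,\quad m_i\in M(J).$$

Choose $\phi_i$ for $m_i$ as in Lemma 4.5, and put $\rho=\nu\tilde w-\sum x_i\phi_i$. Then $\partial\rho=0$. So $\rho$ comes from $P(\operatorname{Spec}F)$, and $\delta\rho=0$. Lemma 4.4 with $k=2$ gives $\ell(\rho)\in\nu^2R\subset\nu IR$. Thus
$$\nu\,\ell(\tilde w)=\ell(\rho)+\sum x_i\ell(\phi_i)\in\nu IR,$$
and so $\ell(\tilde w)\in IR$.

Modulo $I$, the group law is additive, and (1) gives $\theta_{\tilde w}=\pm\lambda(h_1^2-h_0^2)$. So the image of $\ell(\tilde w)$ in $R/IR=\mathbb Z/n$ is $\pm2\lambda$. Hence $n\mid2\lambda$. ∎

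**Corollary 4.6.** *If $p\mid e$ and $N\ge3$, the $p$-part of $q/e$ divides $o(A)$.*

*Proof.* By Lemma 2.2 we may assume that $N$ is large. Apply Proposition 4.1 to $w=o(A)y$, for which $2\lambda=o(A)e$. ∎

## 5. Proof of Theorem A and its corollary

We first recall that an integer $m$ which kills $\xi$ kills $SK_1(A_K)$ for every field $K/F$. Indeed, $m\xi=0$ already holds in $K_1(A\otimes\mathcal O(U))$ for some nonempty affine open $U\subset G$. So $m$ kills the classes of all points of $U(K)$. If $K$ is infinite, then $G(K)$ is Zariski dense, and hence $G(K)=U(K)U(K)^{-1}$. If $K$ is finite, then $SK_1(A_K)=0$.

It suffices to prove Theorem A for $d=p^s>1$. Then $N\ge d^2\ge4$. Let $K$ be the function field of the Severi–Brauer variety of $A^{\otimes d}$. The exponent of $A_K$ divides $d$. The index reduction formula of Schofield and Van den Bergh [SV] gives
$$\operatorname{ind}(A_K^{\otimes j})=\gcd_{i\ge0}\ \iota_{j+di}.$$

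We claim that $d^2$ divides every $j^2\iota_{j+di}$. This is clear if $d\mid j$. Otherwise $j$ and $j+di$ have the same $p$-adic valuation, and $d^2\mid(j+di)^2\iota_{j+di}$ by hypothesis.

Thus $d^2\mid q(A_K)$. So $p\mid e(A_K)$, and $d$ divides $q(A_K)/e(A_K)$. By Corollary 4.6 and Lemma 2.2, the group $SK_1(A_{K(G)})$ contains an element whose order is divisible by $d$. By the first paragraph, $d$ divides the order of $\xi$. ∎

For the Corollary, suppose $p^2\mid\operatorname{ind}A$. If $p\nmid j$, then $p^2\mid\iota_j$. If $p\mid j$, then $p^2\mid j^2$. So $p^2\mid q$, and $\xi\ne0$. By Voskresenskiĭ's theorem, $SK_1(A_K)$ is the group of R-equivalence classes of $G(K)$. For a retract rational group, this is trivial over every infinite $K$. ∎

## 6. Proof of Theorem B

Assume $p\ne\operatorname{char}F$. Let $\mathcal U(G)\subset H^0(G,\mathcal H)$ be the subgroup of sections that vanish at 1.

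If $A$ is split, the generic point of $G$ is a product of elementary matrices. It is therefore joined to 1 by an affine line, and $\mathcal U(G)=0$ by homotopy invariance. By transfer, $\mathcal U(G)=0$ whenever $p\nmid e$. So assume $p\mid e$.

**Step 1: quaternion algebras.** Let $A$ be a quaternion division algebra. Then $G=Y\setminus W$, where $Y$ is a smooth isotropic projective quadric threefold and $W$ is an anisotropic quadric surface. The field $F(W)$ splits $A$, so any $v\in\mathcal U(G)$ dies over it. The residue of $v$ along $W$ thus dies in $F(W\times W)$. This field is purely transcendental over $F(W)$, so the residue is zero. Hence $v$ is unramified on the rational variety $Y$, and $v=0$.

This settles $N=2$. Note also that $CH^3(G)\ne0$ in this case, because every closed point of $W$ has even degree. From now on $N\ge3$.

**Step 2: $\mathcal U(G)$ is cyclic of order $o(A)$.** Since $\mathcal U(\bar G)=0$, (T1) and Lemma 2.1 show that $y$ generates $\tilde H^{5,3}_{\rm et}(G)$. It remains to prove that $\mathcal U(G)\to CH^3(G)$ is zero.

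We have $K_0(G)=\mathbb Z$ [Le]. Riemann–Roch without denominators then gives $2\,CH^3(G)=0$, which settles odd $p$.

Let $p=2$. In the Brown–Gersten spectral sequence, $CH^3(G)$ must be killed by differentials. Those leaving $H^0(G,\mathcal K_1)=F^\times$ vanish. So $CH^3(G)$ is generated by the differential $z$ of the generator $c_2$ of $H^1(G,\mathcal K_2)=H^{3,2}(G)$.

Suppose that $v\in\mathcal U(G)$ maps to $z$. Choose $K/F$ with $\operatorname{ind}A_K=2$, and write $A_K=M_k(A')$ with $A'$ a quaternion division algebra. Restrict to $G'=\mathrm{SL}_1(A')\subset G_K$. The class $c_2$ restricts to $c_2$, so $z$ restricts to a generator of $CH^3(G')\neq0$. But $v$ restricts to zero by Step 1, a contradiction.

**Step 3: $o(A)$ divides $q/e$.** For $1\le i\le N$, the algebra $\lambda^iA$ has degree $\binom Ni$ and is Brauer equivalent to $A^{\otimes i}$ [KMRT, §10.A]. Hence $\iota_i\mid\binom Ni$, and $G$ has an $F$-representation $\rho_i$ that becomes $\iota_i$ copies of $\bigwedge^i$ over $F_s$. In $K_1(\mathbb G_m\times\bar J)$ we have
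$$r^*[{\textstyle\bigwedge^i}]=t\cdot[L\otimes{\textstyle\bigwedge^{i-1}}(\mathcal O^N/L)]=t\cdot\sum_{j=1}^i(-1)^{j-1}\binom N{i-j}[L^j].$$
By (T2) and (1), for $k=1,2$ the class $c_{k+1}(\rho_i)$ becomes $\kappa_{i,k}c_{k+1}$ on $\bar G$, where
$$\kappa_{i,k}=\sum_{j=1}^i(-1)^{j-1}\iota_i\binom N{i-j}j^k .$$
Now $\iota_j$ divides $\iota_i\iota_{i-j}$, which divides $\iota_i\binom N{i-j}$. So $\kappa_{i,k}$ equals $\pm i^k\iota_i$ plus an integer combination of the $j^k\iota_j$ with $j<i$. Also $\iota_j=\iota_{\gcd(j,e)}$, so indices $j\le N$ suffice in the definition of $q$. Thus the $\kappa_{i,2}$ generate the ideal $(q)$, and $e$ divides every $\kappa_{i,1}$.

For odd $p$, it follows that $(q/2)c_3$ comes from $\tilde H^{5,3}(G)$.

For $p=2$, we have $Sq^2c_2=c_3$ modulo 2 on a split $\mathrm{SL}_M$, $M\ge3$. This follows from (1), since $\gamma^*$ is injective on $\tilde H^{5,3}(\mathrm{SL}_M,\mathbb Z/2)=\mathbb Z/2$. By Lemma 2.1, the class $c_2(\rho_i)=\kappa_{i,1}c_2$ is divisible by 2 on $G$. Hence so is $c_3(\rho_i)$, and again $(q/2)c_3$ comes from $\tilde H^{5,3}(G)$.

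In both cases $(q/e)y$ is motivic, by the injectivity in Lemma 2.1. Together with Corollary 4.6, this shows that $o(A)$ is the $p$-part of $q/e$.

**Step 4: the generator is unramified.** The unramified group is contained in $H^0(G,\mathcal H)=H^4(F)\oplus\mathcal U(G)$. It remains to show that $y_{F(G)}(\xi)$ is unramified.

Let $K$ be the completion of $F(G)$ at a discrete valuation trivial on $F$, with valuation ring $\mathcal O$. Write $A\otimes\mathcal O=M_k(\mathcal B)$, where $\mathcal B$ is an Azumaya algebra whose residue algebra is a division algebra. Then $\mathcal B$ is the valuation ring of the division algebra $\mathcal B_K$, so it contains every element of reduced norm one. Hence every class in $SK_1(A_K)$ is represented by a point of $G(\mathcal O)$. The value $y_K(\xi)$ therefore comes from $H^4_{\rm et}(\mathcal O,\mathbb Q_p/\mathbb Z_p(3))$, and its residue is zero. ∎
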